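# Multiplier rigidity in the plane Cremona group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue of McMullen's rigidity theorem for the plane Cremona group. A transformation of given degree, with dynamical degree greater than 1, is determined up to a bounded number of birational conjugacy classes by the traces of its cycles of bounded period. In contrast with dimension one, there is no exceptional family. We deduce this from a descent statement: every such transformation is conjugate to one whose coefficients are algebraic over the field generated by these traces.

## Introduction

The Cremona group $\mathrm{Bir}(\mathbb P^2)$ is the group of birational transformations of the complex projective plane. It resembles a linear group in many respects, and one may ask what plays in it the role of the characteristic polynomial. A first conjugacy invariant is the ***dynamical degree*** $\lambda(f)=\lim(\deg f^n)^{1/n}$. We call $f$ ***loxodromic*** if $\lambda(f)>1$. Since $\lambda$ takes only countably many values, continuous invariants must be sought elsewhere, and periodic points provide them.

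A ***cycle*** of $f$ is a periodic orbit at each point of which $f$ is a local isomorphism. A ***simple fixed point*** of $f^n$ is a point $x$ of a cycle such that $f^n(x)=x$ and $1$ is not an eigenvalue of $Df^n_x$. The two eigenvalues are its ***multipliers***. We denote by $\mathrm{Tr}_n(f)$ the finite set of traces of $Df^n_x$ at these points.

**Examples.** ***i.*** Hénon maps, hyperbolic monomial maps and generic quadratic transformations are loxodromic. So are automorphisms of rational surfaces with positive entropy.

***ii.*** The involutions $(P(y)/x,y)$ satisfy $\mathrm{Tr}_n\subset\{-2\}$. They fix the curves $x^2=P(y)$, so for $\deg P=3$ they already form infinitely many conjugacy classes. Traces therefore cannot classify non-loxodromic elements.

In one variable the basic result is the following.

**Theorem** ([Mc]). *Apart from flexible Lattès maps, a rational map of $\mathbb P^1$ of degree at least $2$ is determined by its multipliers up to finitely many conjugacy classes.*

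Ji and Xie have given another proof and several refinements [JX]. In two variables, Cerveau and Déserti showed that a generic quadratic transformation is determined by the multipliers of its four fixed points [CD, Chapter 3]. They also asked whether topologically conjugate generic quadratic transformations are holomorphically or antiholomorphically conjugate. The closest result to ours is due to Cantat and Dujardin.

**Theorem** ([CDu]). *A Hénon map of given degree is determined up to finitely many choices by the traces of its cycles. The same holds for a composition of Hénon maps once its multidegree and multi-Jacobian are fixed.*

They also treat unstable multipliers, which we do not consider. Their argument is specific to polynomial automorphisms of $\mathbb C^2$. We deal with all loxodromic Cremona transformations.

**Theorem A.** *For every $d$ there are integers $n_0$ and $M$ with the following property. The loxodromic transformations of degree at most $d$ with prescribed sets $\mathrm{Tr}_1,\dots,\mathrm{Tr}_{n_0}$ lie in at most $M$ conjugacy classes of $\mathrm{Bir}(\mathbb P^2)$.*

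This follows from a statement reminiscent of Vinberg's theorem on trace fields of linear groups.

**Theorem B.** *Let $f$ be loxodromic, $U\subset\mathbb P^2$ a dense Zariski open set, and $\Bbbk_0$ an algebraically closed subfield of $\mathbb C$. Assume that $\operatorname{tr}Df^n_x\in\Bbbk_0$ for every $n$ and every simple fixed point $x$ of $f^n$ whose cycle lies in $U$. Then $f$ is conjugate to a transformation defined over $\Bbbk_0$.*

In particular, a loxodromic transformation with algebraic multipliers is conjugate to one defined over a number field. We also obtain two consequences.

**Corollary C.** *Let $(f_t)_{t\in T}$ be an irreducible algebraic family of Cremona transformations with a loxodromic member. Either the $f_t$ are all conjugate for $t$ in a dense Zariski open set, or some multiplier, as an algebraic function of $t$, takes all but finitely many complex values. Thus every non-trivial family bifurcates.*

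**Corollary D.** *The loxodromic transformations of degree at most $d$ that are conjugate to a given one by a $C^1$ diffeomorphism of $\mathbb P^2(\mathbb C)$ lie in finitely many birational conjugacy classes.*

The text is organized as follows. Chapter 1 provides a supply of periodic points. In Chapter 2 we consider a derivation $\partial$ of $\mathbb C$ that kills all traces, and state that it extends to a derivation of $\mathbb C(x,y)$ commuting with $f$. This is an algebraic counterpart of Livšic's theorem.

Chapter 3 proves this statement when $f$ preserves a web. Chapter 4 treats the general case and is the heart of the proof. We cut each cycle into two arcs, so that periodic points become intersection points of two varieties. The vanishing of the derivative of the trace is one equation too many. A converse to Bézout's theorem then shows that there would be too few periodic points.

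In Chapter 5 we remove the poles of the extended derivation and take its field of constants. Chapter 6 concludes. The integers $n_0$ and $M$ obtained in this way are not explicit.

## Chapter 1. Periodic points of loxodromic transformations

### 1.1. Some definitions and notation

Topological terms refer to the Zariski topology. The degree of an affine algebraic set is the sum of the degrees of its irreducible components. It satisfies $\deg(Y\cap Y')\le\deg Y\deg Y'$ and does not increase under linear projections [He].

A birational surface map with $\lambda>1$ has no iterate preserving a fibration [DF]. Hence a very general point has a dense forward orbit under every iterate [AC].

A dense open set $U\subset\mathbb C^2$ is ***adapted*** to $f$ if $f$ restricts to an open immersion $U\to\mathbb C^2$. Every dense open set contains an adapted one. We put
$$U_n=\{x:\ x,f(x),\dots,f^{n-1}(x)\in U\},$$
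and write $\mathrm{Per}_n(f,U)$ for the set of simple fixed points of $f^n$ in $U_n$. Such a point is a ***saddle*** if its multipliers satisfy $|\mu_1|>1>|\mu_2|$.

**Lemma 1.1.** *Given $d$ and $\lambda_0>1$, there is $C$ such that $\lambda(f)^n\le\deg f^n\le C\lambda(f)^n$ whenever $\deg f\le d$ and $\lambda(f)\ge\lambda_0$.*

*Proof.* The first inequality follows from submultiplicativity. For the second, $f$ acts on the Picard–Manin hyperbolic space with translation length $\log\lambda(f)$, and the class $\ell$ of a line satisfies $\cosh\operatorname{dist}(\ell,f^n\ell)=\deg f^n$ [Ca]. If $r$ is the distance from $\ell$ to the axis of $f$, then
$$\cosh r\cdot\sinh\left(\tfrac12\log\lambda(f)\right)\le\sinh\left(\tfrac12\operatorname{dist}(\ell,f\ell)\right).$$
So $r$ is bounded in terms of $d$ and $\lambda_0$. Finally $\operatorname{dist}(\ell,f^n\ell)\le 2r+n\log\lambda(f)$. ∎

### 1.2. Saddle points

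Jonsson and Reschke [JR] proved that a loxodromic map defined over a number field satisfies the Bedford–Diller condition [BD] on a suitable smooth projective model. Under that condition, Dujardin [Du, Theorem 2] proved that $f^n$ has at least $(1-o(1))\lambda(f)^n$ saddle fixed points. We need their whole cycles to avoid a given curve.

**Lemma 1.2.** *Let $f$ be loxodromic and defined over $\overline{\mathbb Q}$, and let $U$ be adapted. Then $\mathrm{Per}_n(f,U)$ contains at least $(1-o(1))\lambda(f)^n$ saddles.*

*Proof.* Work on the model $X\subset\mathbb P^r$ above, and put $\lambda=\lambda(f)$. Outside a curve, $X$ is isomorphic to an open subset of $U$. Let $D$ be a component of this curve, and write $n=a+b$ with $a=\lfloor n/2\rfloor$.

At a saddle fixed point of $f^n$ lying on $D$, the maps $f^a$ and $f^{-b}$ agree. They induce morphisms of degree $O(\lambda^{n/2})$ from the normalization of $D$ to $\mathbb P^r$. These morphisms are distinct, because a saddle is an isolated fixed point. So they agree at $O(\lambda^{n/2})$ points. Therefore only $O(n\lambda^{n/2})$ saddles have a cycle meeting $D$. ∎

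### 1.3. Specialization

Let $f$ be loxodromic and $U$ adapted. Let $R\subset\mathbb C$ be a finitely generated $\overline{\mathbb Q}$-algebra over which $f$, $f^{-1}$ and the open immersion $f|_U$ are defined. An index $s$ denotes specialization at a closed point of $\operatorname{Spec}R$. Xie's semicontinuity theorem [Xi] says that, for each $\lambda'<\lambda(f)$, we have $\lambda(f_s)>\lambda'$ for $s$ in a dense open set.

**Lemma 1.3.** *A regular function on the $R$-scheme $U_n$ which vanishes on $\mathrm{Per}_n(f,U)$ also vanishes on $\mathrm{Per}_n(f_s,U_s)$. Moreover, $\mathrm{Per}_n(f,U)\neq\emptyset$ for large $n$.*

*Proof.* The conditions $f^n(x)=x$ and $\det(1-Df^n_x)\ne0$ define a subscheme of $U_n$ which is étale over $R$. Its generic fibre is therefore dense, which gives the first assertion. For the second, apply the first to the function $1$ and use Lemma 1.2 for a loxodromic $f_s$. ∎

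As $U$ is arbitrary, the simple fixed points of the iterates of $f$ are dense.

## Chapter 2. Derivations and jets

### 2.1. Invariant lifts

Let $\partial$ be a derivation of the field $\mathbb C$. For $h\in K=\mathbb C(x,y)$, let $h^\partial$ be its image under the extension of $\partial$ that kills the coordinates. A ***lift*** of $\partial$ is a derivation $\xi$ of $K$ extending $\partial$. It has the form $\xi(h)=h^\partial+Dh\cdot w$ for a rational vector field $w$. It is ***invariant*** if it commutes with $f^*$, that is, if
$$w\circ f=Df\cdot w+f^\partial.\tag{1}$$
Lifts form an affine space. By averaging, a lift invariant under an iterate of $f$ yields a lift invariant under $f$.

The next statement is proved in Chapters 3 and 4.

**Theorem 2.1.** *Let $f$ be loxodromic and $U$ adapted. If $\partial(\operatorname{tr}Df^n_x)=0$ for all $n$ and all $x\in\mathrm{Per}_n(f,U)$, then $\partial$ has an invariant lift.*

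### 2.2. The cocycle of jets

Let $\mathfrak m=(z_1,z_2)$, and let $G$ be the group of substitutions
$$g:\ z\mapsto Az+\tfrac12S(z,z)+\varepsilon(b+Bz)$$
taken modulo $(\varepsilon^2,\varepsilon\mathfrak m^2,\mathfrak m^3)$. Here $A\in\mathrm{GL}_2$, $S$ is a symmetric bilinear map with values in $\mathbb C^2$, $b\in\mathbb C^2$ and $B\in\mathfrak{gl}_2$. Through the dual of its action on the truncated polynomial algebra, we regard $G$ as a subgroup of $\mathrm{GL}_9\subset\mathrm{Mat}_9$.

Let $G_1$ be the subgroup $\{A=1\}$, and let $N\simeq\mathfrak{gl}_2$ be the subgroup $\{A=1,\ S=0,\ b=0\}$. The quotient $G_1/N$ is the vector group of pairs $(b,S)$. A substitution shows that the commutator of $g,g'\in G_1$ is the element
$$S(b',\cdot)-S'(b,\cdot)\tag{2}$$
of $N$. We denote by $N_0$ and $N_1$ the subgroups of $N$ in which $B$ is scalar and traceless respectively. Both are connected and normal in $G$.

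For $x\in U$, let $J(x)\in G$ be the jet of
$$z\mapsto f(x+z)+\varepsilon f^\partial(x+z)-f(x).$$
By the chain rule, $J_n(x)=J(f^{n-1}x)\cdots J(x)$ is the analogous jet of $f^n$. Finally, put
$$\chi(g)=\det(1-A)\operatorname{tr}B+\operatorname{tr}S\big(\operatorname{adj}(1-A)\,b,\ \cdot\ \big),$$
and extend $\chi$ to a polynomial on $\mathrm{Mat}_9$ with rational coefficients.

**Lemma 2.2.** *(i) For $x\in\mathrm{Per}_n(f,U)$, we have $\chi(J_n(x))=\det(1-Df^n_x)\,\partial(\operatorname{tr}Df^n_x)$.*

*(ii) If the eigenvalues of the linear part of $g\in G$ satisfy $|\mu_1|>1>|\mu_2|$, then $\chi$ is non-constant on both $N_0g$ and $N_1g$.*

*Proof.* Let $(A,S,b,B)$ be the components of $J_n(x)$. Applying $\partial$ to $f^n(x)=x$ gives $\partial x=(1-A)^{-1}b$. Hence $\partial(\operatorname{tr}Df^n_x)=\operatorname{tr}B+\operatorname{tr}S(\partial x,\cdot)$, which is (i).

Left multiplication by $B_0\in N$ adds $\det(1-A)\operatorname{tr}(B_0A)$ to $\chi$. In (ii), $\det(1-A)\neq0$, and $A$ is neither scalar nor traceless. ∎

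## Chapter 3. Transformations preserving a web

We say that $f$ ***preserves a web*** if some surface in $\mathbb P(T\mathbb P^2)$ dominating $\mathbb P^2$ is invariant under the differential of an iterate of $f$. Invariant foliations are a special case.

### 3.1. Invariant connections

We use the following theorem of Loray, Pereira and Touzet, which extends work of Corlette and Simpson.

**Theorem** ([LPT, Theorem E]). *Up to projective birational equivalence, a flat meromorphic $\mathfrak{sl}_2$-connection on a projective manifold has one of the following properties.*

1. *It becomes triangular on a generically finite cover.*
2. *It is pulled back by a rational map to a curve.*
3. *Its monodromy is Zariski dense, and is the pull-back, by a rational map, of a tautological representation of a polydisk Shimura orbifold.*

The tautological representations are the Galois conjugates of the actions on the disk factors.

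**Proposition 3.1.** *If an iterate of $f$ preserves a rational connection on the tangent bundle, then $f$ preserves a web.*

*Proof.* Replace $f$ by this iterate. If the traceless part of the curvature is non-zero, its eigendirections give an invariant web. Otherwise the induced connection on $\mathbb P(T\mathbb P^2)$ is flat, and it defines an invariant Riccati foliation $\mathcal H$.

Suppose that $\mathcal H$ has an algebraic leaf dominating $\mathbb P^2$. If there are finitely many such leaves, they form an invariant web. If there are infinitely many, all leaves are algebraic. They are then parametrized by the quotient of $\mathbb P^1$ by the finite monodromy group. The automorphism induced by $f$ on this rational curve has a fixed point, which again gives an invariant web. So we may assume that there is no such leaf. This excludes case 1.

In case 2, let $\pi$ be the map to a curve. The foliation $\mathcal H$ is trivial over the general fibres of $\pi$, hence also over those of $\pi\circ f$. If the latter dominated the curve, the connection on the curve would become projectively trivial on a finite cover. Then $\mathcal H$ would have algebraic leaves. So $f$ preserves the foliation $d\pi=0$.

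In case 3, lift the map to the polydisk over a dense open set, and choose a non-constant coordinate. It is the period map of a polarized variation of Hodge structure on $\operatorname{Ad}\rho$, where $\rho$ is a Galois conjugate of the projective monodromy. The local system $\operatorname{Ad}\rho$ is irreducible, and on a dense open set it is isomorphic to its pull-back by $f$.

An irreducible local system on a quasi-projective manifold carries at most one polarizable variation, up to a shift of indices [De, Proposition 1.13]. Its Hodge bundles are algebraic [Sc, Theorem 4.13]. The kernel of the differential of the period map is therefore an algebraic foliation invariant under $f$. ∎

### 3.2. Construction of an invariant lift

Cantat and Favre [CF] proved the following. Let $g$ be a birational map of a projective surface $Y$ with $\lambda(g)>1$, preserving a foliation. Then there is a dominant rational map $\mathcal A\dashrightarrow Y$, where $\mathcal A$ is $(\mathbb C^*)^2$ or an abelian surface, along which an iterate of $g$ lifts to a group automorphism of $\mathcal A$.

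**Proposition 3.2.** *If a loxodromic $f$ preserves a web, then every derivation of $\mathbb C$ has an invariant lift.*

*Proof.* An iterate of $f$ acts birationally on a component of the invariant surface in $\mathbb P(T\mathbb P^2)$, with the same dynamical degree. It preserves the tautological foliation of that component. We thus obtain a finite extension $L=\mathbb C(\mathcal A)$ of $K$, and an automorphism $\varphi$ of $\mathcal A$ lifting an iterate of $f$.

It is enough to show that $(\mathcal A,\varphi)$ is defined over $\overline{\mathbb Q}$. Indeed, $\partial$ then extends to a derivation $\eta$ of $L$ that kills $\overline{\mathbb Q}(\mathcal A)$, and hence commutes with $\varphi$. The restriction to $K$ of $[L:K]^{-1}\operatorname{Tr}_{L/K}\circ\,\eta$ is a lift invariant under an iterate of $f$.

The case of $(\mathbb C^*)^2$ is clear, so let $\mathcal A$ be abelian. Choose holomorphic $1$-forms $\omega_1,\omega_2$ with $\varphi^*\omega_i=\mu_i\omega_i$ and $|\mu_1|>1>|\mu_2|$. Let $\tilde L$ be the Galois closure of $L/K$, with group $\Gamma$. Extend $\varphi$ to $\tilde L$, and replace it by a power commuting with $\Gamma$.

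For $\gamma\in\Gamma$, write $\gamma^*\omega_1=a\omega_1+b\omega_2$. Then $\varphi^*a=a$ and $\varphi^*b=(\mu_1/\mu_2)b$. Since $\varphi$ preserves no fibration, $a$ is constant and $b=0$. Arguing likewise with $\omega_2$, we get $\gamma^*\omega_i=\zeta_i\omega_i$ for roots of unity $\zeta_i$.

For some $\gamma$ we have $\zeta_1\zeta_2\neq1$, since otherwise $\omega_1\wedge\omega_2$ would descend to a holomorphic form on $\mathbb P^2$. Let $\pi$ be the map from a model of $\tilde L$ to $\mathcal A$. The image of $(\pi,\pi\circ\gamma)$ in $\mathcal A\times\mathcal A$ has constant tangent plane, equal to the graph of $\zeta=\operatorname{diag}(\zeta_1,\zeta_2)$. So it is a translate of an abelian subvariety, and $\zeta\in\operatorname{End}(\mathcal A)\otimes\mathbb Q$.

The eigenvalues of $\varphi$ on $H^1(\mathcal A,\mathbb Q)$ are the $\mu_i$ and $\bar\mu_i$. Each irreducible factor of its characteristic polynomial has constant term $\pm1$, so it has roots of both moduli. Thus $\mathbb Q[\varphi]$ is either a quartic field or a real quadratic field. In the second case it does not contain $\zeta$, which has finite order and differs from $\pm1$.

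In both cases, the commutative semisimple algebra $\mathbb Q[\varphi,\zeta]$ has dimension at least $4$. So $\mathcal A$ has complex multiplication, and it is defined over $\overline{\mathbb Q}$ together with all its endomorphisms. ∎

## Chapter 4. Transformations preserving no web

We finish the proof of Theorem 2.1 by contradiction. Throughout this chapter its hypotheses hold, $\lambda=\lambda(f)$, and $\partial$ has no invariant lift. By Chapter 3, $f$ preserves no web, and no iterate of $f$ preserves a rational connection.

### 4.1. The varieties $V_m$ and $W_m$

In $\mathbb A=\mathbb C^2\times\mathbb C^2\times\mathrm{Mat}_9$, let $V_n$ be the closure of the set of points
$$v_n(x)=(x,f^n(x),J_n(x)),\qquad x\in U_n.$$

**Lemma 4.1.** *We have $\deg V_n\le C_1\lambda^n$. The constant $C_1$ depends only on upper bounds for the degrees of $f$ and of the entries of $J$, and on a lower bound $\lambda_0>1$ for $\lambda$.*

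*Proof.* The surface $V_n$ is the image of the closure of $\{(x,f(x),\dots,f^n(x))\}$ in $(\mathbb P^2)^{n+1}$. The map is given by forms of a fixed degree $c$ in each group of variables. Hence
$$\deg V_n\le c^2\sum_{0\le i,j\le n}\deg f^{|i-j|},$$
and Lemma 1.1 applies. ∎

We take $\lambda_0=\sqrt\lambda$. The same $C_1$ then serves for every specialization $(f_s,J_s)$ with $\lambda(f_s)\ge\lambda_0$.

Let $e$ be the least integer for which there exist a constant $\Delta$, an infinite set $I\subset\mathbb N$, and irreducible varieties $W_m$ with
$$V_m\subset W_m\subset\mathbb A,\qquad\dim W_m=e,\qquad\deg W_m\le\Delta\qquad(m\in I).$$
Minimality of $e$ gives the following principle.

**(M)** *Proper closed subsets $Z_m\subset W_m$ of bounded degree contain $V_m$ for only finitely many $m\in I$.*

Consider the map
$$\Psi(x,y,g)=\big(f(x),f(y),J(y)\,g\,J(x)^{-1}\big).$$
It is regular over $U\times U$ and preserves every $V_n$.

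**Lemma 4.2.** *For large $m\in I$:*

1. *$W_m$ is invariant under $\Psi$;*
2. *$W_m$ dominates $\mathbb C^2\times\mathbb C^2$;*
3. *at a general point of $V_m$, the fibre of $W_m\to\mathbb C^2\times\mathbb C^2$ has local dimension $e-4$.*

*Proof.* For the first assertion, apply (M) to the closure of $W_m\cap\Psi^{-1}(W_m)$.

The closure $\Sigma$ of the projection of $W_m$ has degree at most $\Delta$ and is invariant under $f\times f$. It contains the graph of $f^m$, whose degree tends to infinity. So $\dim\Sigma\ge3$ for large $m$.

If $\dim\Sigma=3$, then $\Sigma'=(\mathrm{id}\times f^{-m})(\Sigma)$ is an invariant hypersurface containing the diagonal. For general $x$, the curve $\{y:(x,y)\in\Sigma'\}$ passes through $x$. Its tangents at $x$ define an invariant web, which is excluded. This proves the second assertion.

The points of $W_m$ where the fibre has dimension greater than $e-4$ form a proper closed subset. Its degree is bounded, since the $W_m$ belong to a bounded family. So (M) gives the third assertion. ∎

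### 4.2. Symmetries of $W_m$

The group $G$ acts on $\mathbb A$ by left multiplication on the last factor. The next proof uses the Picard–Vessiot construction of the Galois group of a difference equation.

**Proposition 4.3.** *For large $m\in I$, the variety $W=W_m$ is stable under $N_0$ or under $N_1$.*

*Proof.* Assume not. Then the points of $W$ whose $N_0$-orbit and $N_1$-orbit both leave $W$ form a dense open set $W^\circ$. Its projection contains a dense open set $O\subset\mathbb C^2\times\mathbb C^2$.

By Lemma 1.3, there is a point $p\in\mathrm{Per}_\nu(f,U)$, for some $\nu$, such that $O$ meets $\{p\}\times\mathbb C^2$. Put $c=J_\nu(p)$, and let $T$ be the closure in $G$ of the group generated by $c$. It is commutative. On $\mathbb C^2\times G\times T$, consider
$$\Phi(y,u,\gamma)=\big(f^\nu(y),\,J_\nu(y)u,\,c\gamma\big).$$
This map is birational and commutes with right translations by $G\times T$.

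*Step 1: a minimal invariant variety.* Among the irreducible closed subsets which dominate $\mathbb C^2$ and are invariant under some power of $\Phi$, choose one, $Q$, of minimal dimension. Say it is invariant under $\Phi^r$.

Let $y$ be very general, so that its forward orbit under $f^{\nu r}$ is defined and dense. We claim:

**(∗)** *A closed $\Phi^r$-invariant set which meets $Q$ above $y$ contains $Q$.*

Indeed, the intersection dominates $\mathbb C^2$. Its dominant components of largest dimension are permuted by $\Phi^r$, and minimality gives the claim.

Apply (∗) to the right translates of $Q$. It follows that the fibre $Q_y$ is a single orbit of the stabilizer $\tilde H\subset G\times T$ of $Q$. By constructibility, this holds for general $y$. Let $H$ be the projection of $\tilde H$ to $G$.

*Step 2: the group $H$ is large.* Suppose that $H$ preserves a non-empty finite subset $F$ of some $G$-variety. Then $y\mapsto uF$, where $(u,\gamma)\in Q_y$, is a well-defined algebraic multivalued map. It is equivariant for the cocycle $J_{\nu r}$. We apply this to three actions of $G$.

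- The group $H$ has no finite orbit in $\mathbb P(\mathbb C^2)$, since $f$ preserves no web. So the image of $H$ in $\mathrm{GL}_2$ contains $\mathrm{SL}_2$, and it is reductive.
- It has no fixed point for the affine action $w\mapsto Aw+b$. Such a point would give a solution of (1) for an iterate of $f$.
- It has no fixed point for the affine action on Christoffel symbols, $\Gamma'(Av,Av')=A\Gamma(v,v')-S(v,v')$. Such a point would give an invariant rational connection.

A reductive group acting affinely on an affine space has a fixed point. So neither $b$ nor $S$ vanishes identically on $H\cap G_1$.

The image $\mathfrak u$ of $H\cap G_1$ in $G_1/N$ is an $\mathrm{SL}_2$-invariant linear subspace, and $b$ takes all values on it. Suppose that all the commutators (2) vanish on $\mathfrak u$. Then $b=0$ forces $S=0$, so $S=S_b$ is an equivariant linear function of $b$. Moreover $S_b(b',v)$ is symmetric in its three arguments. It is therefore an invariant element of $\mathrm{Sym}^3(\mathbb C^2)^*\otimes\mathbb C^2$. This representation has no non-zero invariants, so $S\equiv0$, a contradiction.

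Thus $[H,H]\cap N$ is a non-zero $\mathrm{SL}_2$-submodule of $\mathfrak{gl}_2$, and it contains some $N_i$. Since $T$ is commutative,
$$N_i\times\{1\}\subset[\tilde H,\tilde H]\subset\tilde H.$$

*Step 3: conclusion.* Choose a very general $y$ with $(p,y)\in O$. Choose also a point $(p,y,g)\in W^\circ$ and a point $(u,\gamma)\in Q_y$. Consider the closed set
$$\big\{(y',u',\gamma'):\ (p,\,y',\,u'u^{-1}g\gamma\gamma'^{-1})\in W\big\}.$$
It is $\Phi$-invariant, because $W$ is $\Psi^\nu$-invariant. It contains $(y,u,\gamma)$, so it contains $Q$ by (∗).

In particular, $(p,y,uhu^{-1}g)\in W$ for all $h\in N_i$. Since $N_i$ is normal in $G$, this contradicts the definition of $W^\circ$. ∎

### 4.3. Counting periodic points

We use Walsh's converse to Bézout's theorem, which refines a result of Chardin and Philippon [CP].

**Theorem** ([Wa, Theorem 1.3]). *An irreducible variety $V\subset\mathbb C^e$ of codimension $q$ is a component of the zero set of $q$ polynomials whose product of degrees is at most $C_2\deg V$. The constant $C_2$ depends only on $e$.*

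We also need an elementary count.

**Lemma 4.4.** *Let $Y$ be an affine algebraic set, and let $P_1,\dots,P_q$ be polynomials of degrees $1\le\delta_1\le\dots\le\delta_q$. The set $Y\cap\{P_1=\dots=P_q=0\}$ has at most $\delta_2\cdots\delta_q\deg Y$ isolated points at which $Y$ has local dimension less than $q$.*

*Proof.* We may assume that $Y$ is irreducible of dimension $r<q$. If $P_1$ vanishes on $Y$, discard it. Otherwise the components of $Y\cap\{P_1=0\}$ have dimension $r-1$ and total degree at most $\delta_1\deg Y$. By induction on $q$, the number of isolated points is at most $\deg Y$ times the product of the $r$ largest degrees. ∎

*End of the proof of Theorem 2.1.* Fix a large $m\in I$.

*Equations for $V_m$.* Choose a linear projection $\mathbb A\to\mathbb C^e$ which is finite on $W_m$. Apply Walsh's theorem to the image of $V_m$, and pull the polynomials back. We obtain $P_1,\dots,P_{e-2}$, of degrees $\delta_1\le\dots\le\delta_{e-2}$, none of which vanishes identically on $W_m$, with
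$$\delta_1\cdots\delta_{e-2}\le C_2C_1\lambda^m.\tag{3}$$
Since the projection is finite, $V_m$ is a component of $W_m\cap\{P_1=\dots=P_{e-2}=0\}$. By (M), $\delta_1\to\infty$ as $m\to\infty$. We shall show that $\delta_1$ is bounded.

There is a dense open set $U'\subset U_m$ such that, for $x\in U'$:

(a) the fibre of $W_m\to\mathbb C^2\times\mathbb C^2$ has dimension at most $e-4$ at $v_m(x)$;

(b) near $v_m(x)$, the set $W_m\cap\{P_1=\dots=P_{e-2}=0\}$ coincides with $V_m$.

*Specialization.* All these data are defined over a ring $R$ as in §1.3. For $s$ in a dense open subset of $\operatorname{Spec}R$, the set $U'_s$ is non-empty and the following properties persist: (a), (b), the inclusion $V_m\subset W_m$, the bound $\deg W_m\le\Delta$, and the stability of $W_m$ under the group $N_i$ of Proposition 4.3.

By Xie's theorem, we may also require that $\lambda_s=\lambda(f_s)$ satisfies
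$$\lambda_s\ge\lambda_0,\qquad\lambda^m\le2\lambda_s^m.\tag{4}$$
By Lemmas 2.2(i) and 1.3, $\chi\circ J_n$ vanishes on $\mathrm{Per}_n(f_s,U_s)$ for every $n$. From now on all objects are specialized at $s$, and we omit the index except in $\lambda_s$.

*Cutting the cycles.* For $n=m+l$, put
$$Y_l=\big\{(x,y,g,h):\ (x,y,g)\in W_m,\ \ (y,x,h)\in V_l,\ \ \chi(hg)=0\big\},$$
where $V_l$ is built from the specialized $f$ and $J$. By Lemma 4.1,
$$\deg Y_l\le2\deg\chi\cdot\Delta\,C_1\lambda_s^{\,l}.\tag{5}$$

Let $x\in\mathrm{Per}_n(f,U')$ be a saddle, and put $y=f^m(x)$. Since $J_l(y)J_m(x)=J_n(x)$, the point $\hat x=(x,y,J_m(x),J_l(y))$ lies in $Y_l$.

We claim that $Y_l$ has dimension at most $e-3$ at $\hat x$. Project $Y_l$ to the variable $y$. The fibre through $\hat x$ is the zero set of $g\mapsto\chi(J_l(y)g)$ in the fibre of $W_m$ over $(x,y)$.

Each component of the latter fibre through $J_m(x)$ has dimension at most $e-4$, by (a). It is stable under the connected group $N_i$, so it contains $N_iJ_m(x)$. Now $J_l(y)N_iJ_m(x)=N_iJ_n(x)$, and $\chi$ is non-constant on this set by Lemma 2.2(ii). The zero set thus has local dimension at most $e-5$. As $y$ varies in a plane, the claim follows.

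Next, $\hat x$ is isolated in $Y_l\cap\{P_1=\dots=P_{e-2}=0\}$. Indeed, by (b), nearby points of this set come from fixed points of $f^n$, and $x$ is an isolated fixed point.

Lemmas 1.2 and 4.4, together with (3) and (5), now give
$$(1-o(1))\,\lambda_s^{m+l}\le2\deg\chi\cdot\Delta\,C_1\lambda_s^{\,l}\cdot\frac{C_2C_1\lambda^m}{\delta_1}\qquad(l\to\infty).$$
By (4), we get $\delta_1\le4\deg\chi\cdot\Delta\,C_1^2C_2$. This bound does not depend on $m$, which is the required contradiction. ∎

## Chapter 5. Integration of an invariant lift

An invariant lift is only a rational vector field. Commuting with a birational map of infinite order does not make such a field algebraically integrable, as the Painlevé equations and their Bäcklund transformations show. We use exponential degree growth once more.

**Proposition 5.1.** *Let $\Bbbk'\subset\Bbbk$ be algebraically closed subfields of $\mathbb C$, with $\Bbbk$ algebraic over $\Bbbk'(t)$ and $t\notin\Bbbk'$. Let $f$ be loxodromic and defined over $\Bbbk$. If $d/dt$ extends to a derivation $\xi$ of $\Bbbk(x,y)$ commuting with $f$, then $f$ is conjugate over $\Bbbk$ to a transformation defined over $\Bbbk'$.*

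The conclusion may be checked after enlarging $\Bbbk'$, keeping $t$ transcendental, since the new constants can then be specialized. So we may assume that $\Bbbk'\simeq\mathbb C$.

### 5.1. Removing the poles

**Lemma 5.2.** *There is a smooth projective model of $\Bbbk(x,y)$ whose local rings are all stable under $\xi$.*

*Proof.* Let $E$ be a prime divisor on a normal model, with uniformizer $u$. Let $p(E)$ be the least integer $j$ such that $u^j\xi(\mathcal O_E)\subset\mathcal O_E$. It depends only on the valuation, and it is non-negative since $\xi(t)=1$. On a normal model $X$, put $\Pi_X=\sum p(E)E$.

We may regard $\xi$ as a rational vector field on a threefold $\mathbb P^2\times C$, where $C$ is a curve over $\Bbbk'$. It generates a foliation by curves. On any model of the geometric generic fibre, the canonical divisor of this foliation restricts to $\Pi_X$.

By McQuillan and Panazzolo ([MP]; see also [CS]), a foliation by curves on a projective threefold acquires canonical singularities on a projective modification with quotient singularities. We therefore obtain a normal projective model $Y\to\mathbb P^2$ with the following property. The divisor $\Pi_Y$ is $\mathbb Q$-Cartier, and for every smooth model $\rho:X'\to Y$, the divisor $\Pi_{X'}-\rho^*\Pi_Y$ is effective and exceptional.

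Let $X$ be a resolution of $Y$, and let $P$ be the nef part in the Zariski decomposition of $\Pi_X$. By the property above, the nef part of $\Pi_{X'}$ on any higher model $X'$ is the pull-back of $P$, which we still call $P$. We show that $P=0$; compare [CF] for foliations on surfaces.

Choose $X'$ on which $f^n$ and $f^{-n}$ become morphisms to $\mathbb P^2$. For $j=0,\pm n$, let $L_j$ be the pull-back of a line by $f^j$. Since $\xi$ commutes with $f$, these morphisms send $\Pi_{X'}$ to $\Pi_{\mathbb P^2}$. Hence
$$P\cdot L_{\pm n}\le\Pi_{X'}\cdot L_{\pm n}=\deg\Pi_{\mathbb P^2}.$$

Put $D=L_n+L_{-n}$, so that $D^2=2+2\deg f^{2n}$ and $D\cdot L_0=2\deg f^n$. For nef classes, the Hodge index theorem gives $(D^2)(L_0\cdot P)\le2(D\cdot L_0)(D\cdot P)$. Therefore
$$L_0\cdot P\le\frac{4\deg f^n\cdot\deg\Pi_{\mathbb P^2}}{\deg f^{2n}},$$
which tends to $0$ by Lemma 1.1. By the Hodge index theorem again, the effective nef divisor $P$ is zero. So the support of $\Pi_X$ is negative definite, possibly empty.

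By Artin's theorem [Ar, Corollary 6.12], this support can be contracted to finitely many points of a normal proper algebraic space. There $\xi$ is regular in codimension one, hence everywhere by normality.

The derivation $\xi$ preserves the maximal ideal of every singular point. Otherwise, Zariski's lemma [Za, Lemma 4] would write the completed local ring as $R_0[[u]]$, with $R_0$ normal of dimension one. The point would then be smooth.

Hence $\xi$ remains regular on the blow-up of the singular points. It also remains regular after normalization [Se]. Finitely many normalized blow-ups resolve a surface, and a smooth proper algebraic space of dimension two is projective. ∎

### 5.2. The field of constants

The following argument is in the spirit of Buium's descent theory [Bu].

*Proof of Proposition 5.1.* Let $X$ be given by Lemma 5.2, embedded in $\mathbb P^r$ by the complete linear system of a very ample bundle $\mathcal L$. Let $g_{ij}$ be transition functions of $\mathcal L$. The cocycle $\xi(g_{ij})/g_{ij}$ is a coboundary, since $H^1(X,\mathcal O_X)=0$. So $\xi$ extends to an additive operator on $\mathcal L$ satisfying the Leibniz rule.

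Call a point $p$ *horizontal* if $\xi(\mathfrak m_p)\subset\mathfrak m_p$. If a section $\sigma$ vanishes at such a point, so does $\xi\sigma$.

At a simple fixed point $p$ of $f^n$, the ideal $\mathfrak m_p$ is generated by the functions $h\circ f^n-h$ with $h\in\mathcal O_p$. As $\xi$ commutes with $f$, the point $p$ is horizontal. By Lemma 1.3, horizontal points are dense in $X$.

We can therefore choose horizontal points $p_0,\dots,p_{r+1}$ forming a projective frame. Take homogeneous coordinates $\sigma_0,\dots,\sigma_r$ in which $p_0,\dots,p_r$ are the coordinate points and $p_{r+1}=(1:\dots:1)$. The section $\xi\sigma_i$ vanishes at all the coordinate points other than $p_i$, so $\xi\sigma_i=c_i\sigma_i$ with $c_i\in\Bbbk$. Since $\xi(\sigma_i-\sigma_0)$ vanishes at $p_{r+1}$, we get $c_i=c_0$. Thus each $\sigma_i/\sigma_0$ lies in the field $K_0=\ker\xi$.

The fields $K_0$ and $\Bbbk$ are linearly disjoint over $\Bbbk'$. To see this, apply $\xi$ to a shortest $\Bbbk$-linear relation among elements of $K_0$, normalized so that one coefficient is $1$. Together they generate $\Bbbk(x,y)$.

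So $K_0$ is the function field of a surface over $\Bbbk'$. This surface is rational over $\Bbbk$, hence over the algebraically closed field $\Bbbk'$. Write $K_0=\Bbbk'(x',y')$. Since $f$ preserves $K_0$, it is defined over $\Bbbk'$ in the birational coordinates $(x',y')$. ∎

## Chapter 6. Rigidity

### 6.1. The field of traces

*Proof of Theorem B.* The hypothesis is preserved by birational conjugacy, after changing $U$. Among the conjugates of $f$, choose one defined over an algebraically closed field $\Bbbk\supset\Bbbk_0$ of minimal transcendence degree over $\Bbbk_0$. This degree is finite.

Suppose that $\Bbbk\neq\Bbbk_0$. Choose $\Bbbk'\supset\Bbbk_0$ and $t$ as in Proposition 5.1, and extend $d/dt$ to a derivation $\partial$ of $\mathbb C$. By Theorem 2.1, equation (1) has a rational solution over $\mathbb C$. Its solutions of bounded degree form a constructible set defined over $\Bbbk$, so it also has a solution over $\Bbbk$. Proposition 5.1 now contradicts minimality. ∎

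### 6.2. Finiteness

Theorem B applies over any field isomorphic to $\mathbb C$. In particular, it applies over the algebraic closure of the function field of a complex variety. Degrees of iterates can only drop under specialization. So an irreducible family with a loxodromic member has a loxodromic generic member.

**Proposition 6.1.** *For every $d$ there are $n_0$ and $c$ such that, for every finite set $\Lambda\subset\mathbb C$, the loxodromic transformations of degree at most $d$ satisfying*
$$\mathrm{Tr}_n\subset\Lambda\qquad\text{for all }n\le n_0$$
*lie in at most $c(1+|\Lambda|)^c$ conjugacy classes.*

*Proof.* The transformations of degree at most $d$ are parametrized by finitely many irreducible varieties. By Noetherian induction, it suffices to prove the statement on a dense open subset of any irreducible family $(f_z)_{z\in Z}$ with a loxodromic member.

By Theorem B, the generic member can be written $hgh^{-1}$ over $\overline{\mathbb C(Z)}$, where the coefficients of $g$ are algebraic over $\mathbb Q(\tau_1,\dots,\tau_r)$. Here each $\tau_i$ is the trace at a simple fixed point of the $n_i$-th iterate of the generic member.

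These data are defined on an irreducible variety $Z'$ which is generically finite over $Z$. After shrinking $Z'$, the following hold for every $z\in Z'$:

- $f_z=h_zg_zh_z^{-1}$;
- $\tau_i(z)\in\mathrm{Tr}_{n_i}(f_z)$ for each $i$;
- each coefficient of $g_z$ is a root of a non-zero polynomial of bounded degree, determined by $(\tau_1(z),\dots,\tau_r(z))$.

Take $n_0\ge\max n_i$. Under the condition of the statement, the tuple $(\tau_i(z))$ has at most $|\Lambda|^r$ possible values. Each value leaves boundedly many possibilities for $g_z$. Finally, the image of $Z'$ contains a dense open subset of $Z$. ∎

*Proof of Theorem A.* By Bézout's theorem, $|\mathrm{Tr}_n(f)|$ is bounded in terms of $d$ and $n$. Apply Proposition 6.1 to the union of the prescribed sets. ∎

*Proof of Corollary C.* If all traces of the generic member are constant, apply Theorem B over $\overline{\mathbb C(T)}$ with $\Bbbk_0=\mathbb C$, and specialize the conjugacy. Otherwise some multiplier is a non-constant regular function on a generically finite cover of $T$. Such a function omits only finitely many values. ∎

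*Proof of Corollary D.* A $C^1$ conjugacy between $f$ and $g$ matches their cycles and conjugates the real differentials along them. So each multiplier of a simple fixed point of $g^n$ is a multiplier of a simple fixed point of $f^n$, or the complex conjugate of one. Thus $\mathrm{Tr}_1(g),\dots,\mathrm{Tr}_{n_0}(g)$ lie in a finite set depending only on $f$ and $d$. Proposition 6.1 applies. ∎

**Problem.** Find explicit values of $n_0$ and $M$. Can $n_0$ be chosen independently of $d$?

## References

[AC] E. Amerik, F. Campana, *Fibrations méromorphes sur certaines variétés à fibré canonique trivial*, Pure Appl. Math. Q. 4 (2008).

[Ar] M. Artin, *Algebraization of formal moduli II*, Ann. of Math. 91 (1970).

[BD] E. Bedford, J. Diller, *Energy and invariant measures for birational surface maps*, Duke Math. J. 128 (2005).

[Bu] A. Buium, *Differential function fields and moduli of algebraic varieties*, Lecture Notes in Math. 1226 (1986).

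[Ca] S. Cantat, *Sur les groupes de transformations birationnelles des surfaces*, Ann. of Math. 174 (2011).

[CD] D. Cerveau, J. Déserti, *Transformations birationnelles de petit degré*, arXiv:0811.2325.

[CDu] S. Cantat, R. Dujardin, *Multiplier rigidity for complex Hénon maps*, arXiv:2603.09445.

[CF] S. Cantat, C. Favre, *Symétries birationnelles des surfaces feuilletées*, J. reine angew. Math. 561 (2003); corrigendum, 582 (2005).

[CP] M. Chardin, P. Philippon, *Régularité et interpolation*, J. Algebraic Geom. 8 (1999).

[CS] P. Cascini, C. Spicer, *On the MMP for rank one foliations on threefolds*, arXiv:2012.11433.

[De] P. Deligne, *Un théorème de finitude pour la monodromie*, in Discrete groups in geometry and analysis, Progr. Math. 67 (1987).

[DF] J. Diller, C. Favre, *Dynamics of bimeromorphic maps of surfaces*, Amer. J. Math. 123 (2001).

[Du] R. Dujardin, *Laminar currents and birational dynamics*, Duke Math. J. 131 (2006).

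[He] J. Heintz, *Definability and fast quantifier elimination in algebraically closed fields*, Theoret. Comput. Sci. 24 (1983).

[JR] M. Jonsson, P. Reschke, *On the complex dynamics of birational surface maps defined over number fields*, J. reine angew. Math. 744 (2018).

[JX] Z. Ji, J. Xie, *Homoclinic orbits, multiplier spectrum and rigidity theorems in complex dynamics*, Forum Math. Pi 11 (2023).

[LPT] F. Loray, J. V. Pereira, F. Touzet, *Representations of quasiprojective groups, flat connections and transversely projective foliations*, J. Éc. polytech. Math. 3 (2016).

[Mc] C. McMullen, *Families of rational maps and iterative root-finding algorithms*, Ann. of Math. 125 (1987).

[MP] M. McQuillan, D. Panazzolo, *Almost étale resolution of foliations*, J. Differential Geom. 95 (2013).

[Sc] W. Schmid, *Variation of Hodge structure: the singularities of the period mapping*, Invent. Math. 22 (1973).

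[Se] A. Seidenberg, *Derivations and integral closure*, Pacific J. Math. 16 (1966).

[Wa] M. N. Walsh, *The polynomial method over varieties*, Invent. Math. 222 (2020).

[Xi] J. Xie, *Periodic points of birational transformations on projective surfaces*, Duke Math. J. 164 (2015).

[Za] O. Zariski, *Studies in equisingularity I*, Amer. J. Math. 87 (1965).
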